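# Flexibility of the forced Euler equations up to the Osgood threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bulut, Huynh and Palasek constructed, on $\mathbb T^d$ with $d\ge3$, pairs of $C^{1/2-}$ Euler flows with a common force, a common prescribed initial state, and two prescribed final states. We obtain such pairs for every $d\ge 2$, with velocities and force in $C^\beta_{t,x}$ for all $\beta<1$. The velocities can be given any concave non-Osgood modulus of continuity, which is optimal. The two solutions separate immediately and are smooth for all positive times. The main step is an exact controllability theorem: one smooth force can steer two distinct Euler flows to any two distinct smooth states with the same mean.

## 1. Introduction

We consider the forced Euler equations on $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$, $d\ge2$:
$$\partial_tu+\operatorname{div}(u\otimes u)+\nabla p=f,\qquad \operatorname{div}u=0. \tag{1}$$

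### Previous results

Let $V_1,V_2,V_3$ be smooth divergence-free fields with the same mean. For $d\ge3$ and $\beta<\frac12$, Bulut, Huynh and Palasek [BHP, Theorem 1.1] found a force $f=\operatorname{div}F$ with $F\in C_tC_x^{2\beta-}$, and solutions $u,v\in C^{\beta-}_{t,x}$, such that
$$u(0)=v(0)=V_1,\qquad u(T)=V_3,\qquad v(T)=V_2 .$$
Their force is controlled only in a space of negative regularity. Their solutions are smooth outside a set of times of dimension at most $\frac1{2(1-\beta)}+$. They conjectured that $\frac12$ is the threshold for flexibility of (1). I know of no later improvement of this theorem.

Non-uniqueness with better regularity is known for special data.

* Vishik's construction [Vi] (see also [ABC+, CFMS, DM]) gives, for each fixed $\beta<1$, planar solutions in $L^\infty_tC^\beta_x$ with zero datum and a common force in $L^1_tC^\beta_x$.
* Bruè, Colombo, Crippa, De Lellis and Sorella [BCC+] found two admissible bounded solutions on $\mathbb T^3$ with a Hölder force and a particular smooth datum.
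* Without force, Coiculescu [Coi] and Hou, Qin, Song and Zhang [HQSZ] construct non-unique planar flows with vorticity in every finite $L^p$, starting from specially designed non-Lipschitz data. Related work of Choi is discussed in [HQSZ]. Cheskidov, Zeng and Zhang [CZZ] construct $C^{1-\kappa}$ data with infinitely many admissible solutions.

These results do not prescribe arbitrary initial and final states. For passive scalars, sharpness of the Osgood condition was shown in [CK, LLT].

### New results

A *modulus* is a continuous, concave, nondecreasing function $\omega:[0,\infty)\to[0,\infty)$ that vanishes exactly at $0$. It is *Osgood* if $\int_0^1dr/\omega(r)=\infty$. A field $u$ *has modulus* $\omega$ if $|u(t,x)-u(t,x')|\le C\omega(|x-x'|)$ for all $t,x,x'$.

**Theorem 1.** *Let $d\ge2$ and $T>0$. Let $V_1,V_2,V_3$ be smooth divergence-free fields with the same mean, with $V_2\ne V_3$. Let $\omega$ be a non-Osgood modulus and let $\ell\in\mathbb N$. There are a force $f=\operatorname{div}F$ and weak solutions $u,v$ of (1) such that:*

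*(a) $u(0)=v(0)=V_1$, $u(T)=V_3$, $v(T)=V_2$, and $u(t)\ne v(t)$ for every $t\in(0,T]$;*

*(b) $u,v,F$ are smooth on $(0,T]\times\mathbb T^d$;*

*(c) $u,v,f\in C^\beta([0,T]\times\mathbb T^d)$ and $F\in C([0,T];C^{1+\beta})$ for all $\beta\in(0,1)$ simultaneously;*

*(d) $u$ and $v$ have modulus $\omega$, and $u-v\in C([0,T];C^\ell)$.*

For example, one may take $\omega(r)=r\log\frac1r\,(\log\log\frac1r)^2$ near $0$. If $V_2=V_3$, the statement of [BHP] holds with a single smooth flow $u=v$. So Theorem 1 contains their theorem. It raises the velocity exponent from $\frac12-$ to $1-$, gives the force one more derivative, reduces the singular times to $\{0\}$, and includes $d=2$.

The proof rests on the following result about smooth flows.

**Theorem 2.** *Let $d\ge2$ and $T>0$. Let $u_0,v_0,u_1,v_1$ be smooth divergence-free fields with the same mean, with $u_0\ne v_0$ and $u_1\ne v_1$. There is one smooth force for which (1) has smooth solutions $u,v$ on $[0,T]$ with $(u,v)(0)=(u_0,v_0)$ and $(u,v)(T)=(u_1,v_1)$.*

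The modulus of the velocities and the Hölder exponent of the force in Theorem 1 are optimal. This follows from the next statement, which is of classical type (cf. [Yu, CET]) and is proved in Section 7 for completeness.

**Proposition 3.** *Let $u,v$ be continuous weak solutions of (1) with the same force and the same initial datum.*

*(a) If both have an Osgood modulus $\omega$, then $u=v$.*

*(b) Suppose the datum is smooth, $f\in C_tC_x^{1+\alpha}$ for some $\alpha\in(0,1)$, and $u,v\in C_tC_x^\beta$ for some $\beta>\frac12$. Then $u=v$ near $t=0$.*

The two solutions can also be made to follow arbitrary paths.

**Corollary 4.** *Let $\bar u,\bar v$ be smooth divergence-free fields on $[0,T]\times\mathbb T^d$ with time-independent mean, joining $V_1$ to $V_3$ and to $V_2$ respectively. Given $k\in\mathbb N$ and $\varepsilon>0$, the solutions in Theorem 1 can be chosen so that*
$$\|u(t)-\bar u(t)\|_{C^k}+\|v(t)-\bar v(t)\|_{C^k}<\varepsilon$$
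*outside a set of times of measure less than $\varepsilon$.*

The authors of [BHP] leave open the precise meaning of flexibility for a forced system. If it means the conclusion of their theorem, the threshold is $1$ and not $\frac12$. As in [BHP], our force depends on the prescribed states. We make no claim about an h-principle for a fixed force.

### Method

The difference of two solutions satisfies the Euler equation linearized at their average, and the average can be chosen freely. These sum and difference variables also appear in [DF]. We regard the average as a control.

Sections 3 and 4 prove that this bilinear system is exactly controllable. The argument draws on Coron's return method [Cor], Lie brackets as in geometric control theory [AS], and the compactness–uniqueness argument of [BLR]. Loss of derivatives is avoided by using Lagrangian coordinates and translation invariance, following Ebin and Marsden [EM].

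Section 5 repeats one controlled step at infinitely many scales, as in self-similar mixing constructions [De, ACM]. The background $V_1$ is handled by an expansion to arbitrarily high order, in the spirit of [Gr].

## 2. The difference equation

Suppose that smooth divergence-free fields $m,w$ satisfy
$$\partial_tw+m\cdot\nabla w+w\cdot\nabla m+\nabla q=0. \tag{2}$$
Then $u=m+w$ and $v=m-w$ solve (1), with pressures $\pm q$ and the common force
$$f=\partial_tm+m\cdot\nabla m+w\cdot\nabla w. \tag{3}$$

Let $\mathcal V$ be the space of smooth, real, mean-zero, divergence-free fields. For a subspace $\mathcal S\subset\mathcal V$ and $k\in\mathbb Z$, let $\mathcal S^k$ be its closure in $H^k$. We write $\|\cdot\|_k$ for the $H^k$ norm and $\langle\cdot,\cdot\rangle$ for the $L^2$ pairing. The orthogonal projection onto $\mathcal V^0$ is $\mathbb P$.

For divergence-free $a,b$, put
$$L_ab=\mathbb P(a\cdot\nabla b+b\cdot\nabla a),\qquad \operatorname{ad}_ab=a\cdot\nabla b-b\cdot\nabla a,\qquad K_ab=2\mathbb P(b\cdot\nabla a).$$
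The field $\operatorname{ad}_ab$ is the divergence of an antisymmetric matrix, so it lies in $\mathcal V$. Hence
$$L_ab=L_ba,\qquad L_a=\operatorname{ad}_a+K_a, \tag{4}$$
and $K_a$ is a pseudodifferential operator of order $0$. For $w(t)\in\mathcal V$, equation (2) reads $\partial_tw+L_mw=0$.

For a diffeomorphism $X$, let $X^*w=(\nabla X)^{-1}w\circ X$, and let $X_*$ be the inverse of $X^*$. If $X_t$ is the flow of $m$, then $X_{t*}$ is the propagator of $\partial_t+\operatorname{ad}_m$. It preserves $\mathcal V$ and is an isomorphism of every $\mathcal V^k$. By (4) and Duhamel's formula, the same holds for the propagator $U_t$ of $\partial_t+L_m$.

We will use one change of variables twice. Let $Y_t$ be the flow of a field $b$, and let $J=\nabla Y_t$. If $m=b+Y_{t*}\mu$ and $w=Y_{t*}z$, then
$$(\partial_tw+m\cdot\nabla w+w\cdot\nabla m)\circ Y_t=J\dot z+2\dot Jz+\mu\cdot\nabla(Jz)+z\cdot\nabla(J\mu). \tag{5}$$
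This follows from $w\circ Y_t=Jz$ and $(w\cdot\nabla g)\circ Y_t=z\cdot\nabla(g\circ Y_t)$.

**Two settings.** Call a function *even* if $g(x+\pi e_1)=g(x)$, and *odd* if $g(x+\pi e_1)=-g(x)$. These words always refer to this shift. Let $\mathcal V_+$ and $\mathcal V_-$ be the even and odd parts of $\mathcal V$. We treat two choices of a state space $\mathcal S$ and a control space $\mathcal M$ at the same time:
$$\text{(I)}\quad \mathcal S=\mathcal M=\mathcal V;\qquad\qquad \text{(II)}\quad \mathcal S=\mathcal V_-,\quad \mathcal M=\mathcal V_+ .$$
Setting (II) is needed in Section 5, where it makes all error terms have mean zero.

A *control* is an element $m\in C_c^\infty((0,1);\mathcal M)$. Its operators $U_t$ and $X_{t*}$ preserve both $\mathcal S$ and $\mathcal M$. Let $G$ be the set of endpoint pairs $(U_1,X_1)$ of all controls.

Time reparametrization, $m\mapsto\theta'(t)m(\theta(t))$, does not change the endpoint. Controls can therefore be concatenated, and $-m(1-t)$ gives the inverse endpoint. So $G$ is a group. By reparametrization it also contains the endpoints of time-independent fields in $\mathcal M$. Their propagators are $e^{sL_a}$, with $a\in\mathcal M$ and $s\in\mathbb R$.

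## 3. Trajectories with controllable linearization

Write $S\varphi=\nabla\varphi+(\nabla\varphi)^T$.

**Lemma 5.** *Let $W\in\mathcal S$, and let $\varphi\in\bigcup_k\mathcal S^k$ be smooth on an open set $O$. In setting (II), assume $O+\pi e_1=O$. Suppose that*
$$\langle[L_a,L_b]W,\varphi\rangle=0$$
*for all $a,b\in\mathcal M$ supported in $O$. Then $S\varphi=0$ on $O\cap\{W\neq0\}$.*

*Proof.* Extend all expressions complex-multilinearly. If $a$ is supported in $O$ and $z$ is divergence-free, integration by parts gives
$$\langle L_az,\varphi\rangle=-\int a\cdot(S\varphi)z .$$

Take $\xi\in\mathbb Z^d\setminus\{0\}$, a real vector $\zeta\perp\xi$, and a real $\phi\in C_c^\infty(O)$, even in setting (II). For $N\in2\mathbb N$ set
$$a_N=\frac{\zeta(\xi\cdot\nabla)-\xi(\zeta\cdot\nabla)}{iN|\xi|^2}\big(\phi e^{iN\xi\cdot x}\big)=(\phi\zeta+N^{-1}g)e^{iN\xi\cdot x},$$
where $g$ is smooth and independent of $N$. The real and imaginary parts of $a_N$ lie in $\mathcal M$ and are supported in $O$. By (4),
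$$L_{a_N}W=L_Wa_N=iN(W\cdot\xi)\phi\zeta e^{iN\xi\cdot x}+O_{L^2}(1).$$
Therefore
$$0=\langle[L_{a_N},L_{\bar a_N}]W,\varphi\rangle=2iN\int\phi^2(W\cdot\xi)\,\zeta\cdot(S\varphi)\zeta+O(1),$$
and the integral vanishes.

In setting (II) the function $(W\cdot\xi)\,\zeta\cdot(S\varphi)\zeta$ is even. So in both settings it vanishes on $O$. By homogeneity and continuity this holds for all real $\xi\perp\zeta$.

Let $x\in O$ with $W(x)\ne0$. If $\zeta$ is not parallel to $W(x)$, there is $\xi\perp\zeta$ with $W(x)\cdot\xi\ne0$. The quadratic form of the symmetric matrix $S\varphi(x)$ thus vanishes on a dense set, and $S\varphi(x)=0$. ∎

**Lemma 6.** *Let $W\in\mathcal S\setminus\{0\}$, $x_0\in\mathbb T^d$ and $\xi\in\mathbb R^d\setminus\{0\}$. There are $a,b\in\mathcal M$ vanishing near $x_0$, and pairs $(s,t)$ arbitrarily close to $(0,0)$, such that*
$$\xi\cdot(e^{sL_a}e^{tL_b}W)(x_0)\ne0 .$$

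*Proof.* Let $\nu=\delta_{x_0}-(2\pi)^{-d}$ in setting (I), and $\nu=\frac12(\delta_{x_0}-\delta_{x_0+\pi e_1})$ in setting (II). Let $O$ be the complement of the atoms of $\nu$. It is connected because $d\ge2$. Put
$$\varphi=\mathbb P(\xi\nu)=\xi\nu-\nabla h,\qquad h=\xi\cdot\nabla\Delta^{-1}\nu .$$
Then $\langle z,\varphi\rangle=\xi\cdot z(x_0)$ for $z\in\mathcal S$.

On $O$, the function $h$ is harmonic and $S\varphi=-2\nabla^2h$. Since $h$ is unbounded near $x_0$, its Hessian does not vanish identically. By analyticity, it vanishes on no nonempty open subset of $O$. In particular it does not vanish identically on $O\cap\{W\ne0\}$.

Lemma 5 gives $a,b$ supported in $O$ with $\langle[L_a,L_b]W,\varphi\rangle\ne0$. Exchanging them if necessary, we have $\langle L_aL_bW,\varphi\rangle\ne0$. This number is the derivative $\partial_s\partial_t$ at $(0,0)$ of the expression in the statement. ∎

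Fix $W\in\mathcal S\setminus\{0\}$. For $g=(U,X)\in G$ define
$$Z_g=X^*UW\in\mathcal S,\qquad A_g=U^{-1}L_{UW}U:\mathcal M\to\mathcal S .$$
Along a control $m$, write $Z_t$ and $A_t$ for their values at $(U_t,X_t)$. Let $\mathcal N(m)$ be the space of $\varphi\in\bigcup_k\mathcal S^k$ that annihilate $A_t\mathcal M$ for every $t\in[0,1]$. We call $m$ *good for $W$* if:

* **(G1)** for every $x$, the vectors $Z_t(x)$, $t\in[0,1]$, span $\mathbb R^d$;
* **(G2)** $\mathcal N(m)=\{0\}$.

Both properties persist if another control is appended to $m$.

Choose $0\le\chi\in C_c^\infty((0,1))$ equal to $1$ on an interval containing the time support of $m$. Define
$$\Gamma=\int_0^1\chi(t)\,A_t\operatorname{ad}_{Z_t}dt:\ \mathcal S\to\mathcal S .$$

**Lemma 7.** *Assume (G1). For every $k\in\mathbb Z$, the operator $\Gamma:\mathcal S^{k+2}\to\mathcal S^k$ is Fredholm, and*
$$\|\varphi\|_{k+2}\le C_k(\|\Gamma\varphi\|_k+\|\varphi\|_{k+1}). \tag{6}$$
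*Moreover, $\mathcal N(m)$ is a finite-dimensional subspace of $\mathcal S$.*

*Proof.* We first show that $A_t-\operatorname{ad}_{Z_t}$ is bounded on every $\mathcal V^k$, uniformly in $t$. Fix $t$ and put $b(s)=X_{s*}Z_t$. Then $\dot b=-\operatorname{ad}_mb$, $b(0)=Z_t$ and $b(t)=U_tW$. By (4) and the Jacobi identity,
$$\frac d{ds}\big(U_s^{-1}\operatorname{ad}_{b}U_s\big)=U_s^{-1}\big([L_m,\operatorname{ad}_b]+\operatorname{ad}_{\dot b}\big)U_s=U_s^{-1}[K_m,\operatorname{ad}_b]U_s .$$
The last commutator has order $0$, because $\operatorname{ad}_b$ has scalar principal symbol. Integrating over $[0,t]$ and adding the bounded operator $U_t^{-1}K_{U_tW}U_t$ proves the claim.

It follows that $\Gamma-\sum_{i,j}\mathsf a_{ij}\partial_i\partial_j$ is bounded from $\mathcal S^{k+1}$ to $H^k$, where
$$\mathsf a=\int_0^1\chi\, Z_t\otimes Z_t\,dt .$$
Every value of the path $Z_t$ is taken at a time where $\chi=1$. So (G1) makes $\mathsf a(x)$ positive definite for every $x$, and the standard elliptic estimate gives (6).

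The same estimate holds for $(1-\theta)\Delta+\theta\Gamma$, $0\le\theta\le1$. These operators therefore have finite-dimensional kernel and closed range. Since $\Delta:\mathcal S^{k+2}\to\mathcal S^k$ is invertible, homotopy invariance of the index shows that $\Gamma$ is Fredholm of index $0$.

Let $\mathcal N_k\subset\mathcal S^{-k}$ be the annihilator of $\Gamma\mathcal S$. These spaces increase with $k$. Their dimensions equal $\dim\ker(\Gamma|_{\mathcal S^{k+2}})$, which is nonincreasing in $k$. So $\mathcal N_k$ is independent of $k$ and consists of smooth fields. It contains $\mathcal N(m)$. ∎

Call a control a *loop* if $(U_1,X_1)$ is the identity of $G$.

**Lemma 8.** *Every $W\in\mathcal S\setminus\{0\}$ has a good loop.*

*Proof.* Any finite subset of $G$ lies on a loop: go to each of its elements and return along the reversed control.

Let $(x_0,\xi)\in\mathbb T^d\times\mathbb S^{d-1}$. Lemma 6 gives $g=(U,X)$ with $X=\mathrm{id}$ near $x_0$ and $\xi\cdot(UW)(x_0)\ne0$. Hence $\xi\cdot Z_g(x_0)\neq0$. This condition is open in $(x_0,\xi)$, so by compactness finitely many $g$ suffice. A loop through them satisfies (G1).

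Among loops satisfying (G1), choose $m$ with $\dim\mathcal N(m)$ minimal. Let $\varphi\in\mathcal N(m)$; it is smooth by Lemma 7. By minimality, appending a loop through any $g\in G$ does not change $\mathcal N(m)$. So $\varphi$ annihilates $A_g\mathcal M$ for every $g\in G$. By the symmetry in (4),
$$\langle U^{-1}L_aUW,\varphi\rangle=0\qquad\text{for all }a\in\mathcal M,\ (U,X)\in G .$$
Replace $U$ by $e^{tL_b}U$ and differentiate at $t=0$. This gives
$$\langle[L_a,L_b]UW,\varphi_U\rangle=0\qquad\text{for all }a,b\in\mathcal M,$$
where $\varphi_U\in\mathcal S$ is the image of $\varphi$ under the adjoint of $U^{-1}$. By Lemma 5, $S\varphi_U$ vanishes wherever $UW\ne0$.

Fix $x_0$. Lemma 6 gives operators $U_j=e^{s_jL_a}e^{t_jL_b}$ with $(s_j,t_j)\to0$ and $(U_jW)(x_0)\ne0$. Thus $S\varphi_{U_j}(x_0)=0$. The adjoint groups are strongly continuous on every $\mathcal S^k$, so $\varphi_{U_j}\to\varphi$ in $C^1$. Hence $S\varphi(x_0)=0$.

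Since $x_0$ was arbitrary, $\Delta\varphi=\operatorname{div}S\varphi=0$, and so $\varphi=0$. ∎

## 4. Exact controllability

We prove local controllability in a form that allows the perturbations needed in Section 5.

Fix an integer $\sigma>d/2+1$. A *datum* is a triple $\mathsf D=(H,r,V)$. Here $H(t)$ is a smooth $d\times d$ matrix function of $t\in[0,1]$ only, $r(t,x)$ is a smooth vector field, and $V\in\mathcal S$. In setting (I) we require $H=I$ and $r=0$. In setting (II) we require $r$ to be odd. Put
$$|\mathsf D|=\|H-I\|_{C^1}+\|r\|_{C^{\sigma+1}}+\|V\|_{C^{\sigma+1}} .$$

**Proposition 9.** *Let $m^0$ be good for $W$, and let it steer $W$ to $W'$. There are $\varepsilon_0>0$ and a compact set $\Sigma\subset(0,1)$ with the following property. To every datum with $|\mathsf D|<\varepsilon_0$ one can assign a control $m$ with time support in $\Sigma$, a field $w\in C^\infty([0,1];\mathcal S)$ and a smooth $q$, odd in setting (II), such that*
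$$H^TH(\partial_tw+m\cdot\nabla w+w\cdot\nabla m)+2H^T\dot Hw+\nabla q=r, \tag{7}$$
$$w(0)=W,\qquad w(1)=W'+V .$$
*If the datum depends smoothly on a finite-dimensional parameter $p$, then $(m,w,q)$ is jointly smooth in $(p,t,x)$.*

*Proof.* Below, $X^0_t,U_t,Z_t,A_t,\chi,\Gamma$ refer to $m^0$.

We use two standard facts, valid for integers $k>d/2$. First, $H^k$ is an algebra. Second, for smooth $g$, the substitution $(p,h)\mapsto g(p,t,x,h(t,x))$ is a smooth map from $\mathbb R^n\times C^j([0,1];H^k)$ to $C^j([0,1];H^k)$, for $j=0,1$.

Write $\Theta_ag=g(\cdot+a)$. Evaluation at $x=0$ gives the following criterion:

$(\ast)$ If $(a,p)\mapsto\Theta_ag_p$ is smooth with values in $C^0(\mathbb T^d)$, then $g_p(x)$ is jointly smooth in $(p,x)$.

*Step 1: volume-preserving maps.* Let $\eta\in\mathcal V^{\sigma+1}$, and let $\phi\in H^{\sigma+2}$ have mean zero. Then $\det(I+\nabla\eta+\nabla^2\phi)-1$ is a mean-zero element of $H^\sigma$, and its linearization at the origin is $\Delta\phi$. The implicit function theorem gives a unique small zero $\phi(\eta)$, depending smoothly on $\eta$ in a small ball.

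Put $\gamma(\eta)=\eta+\nabla\phi(\eta)$. Then $\gamma(0)=0$, $D\gamma(0)\eta=\eta$, and $\gamma(\eta)$ has mean zero. The map $\mathrm{id}+\gamma(\eta)$ is a volume-preserving $C^1$ diffeomorphism.

By uniqueness, $\gamma$ commutes with translations. It therefore preserves evenness. By $(\ast)$, it also sends smooth families of smooth fields to smooth families of smooth fields.

*Step 2: the Lagrangian equation.* Let $X_t$ be the flow of a control $m$. Put $J=\nabla X_t$ and $E=HJ$. By (5) with $\mu=0$, equation (7) for $w=X_{t*}z$ is equivalent to
$$E^TE\dot z+2E^T\dot Ez+\nabla(q\circ X_t)=J^Tr\circ X_t .$$
Projecting gives
$$\mathbb P(E^TE\dot z+2E^T\dot Ez)=\mathbb P(J^Tr\circ X_t). \tag{8}$$

For a smooth invertible matrix field $E$, the operator $\mathbb PE^TE$ is invertible on $\mathcal V^k$ for every $k\ge0$. Indeed, it is coercive on $\mathcal V^0$. Commuting with derivatives then gives $\|z\|_k\le C_k\|\mathbb PE^TEz\|_k$ by induction. The same bounds hold along the segment joining this operator to the identity, so the method of continuity applies.

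Thus (8) is a linear ordinary differential equation in each $\mathcal V^k$, $k\ge0$, and it preserves parity when $E$ is even. Its solution with $z(0)=W$ yields a solution of (7):

* In setting (II), an odd field annihilated by $\mathbb P$ is the gradient of a unique odd function.
* In setting (I), the pullback of the solution of (2) solves (8), and solutions of (8) are unique.

The same uniqueness shows that $Q_t:=X^{0*}_tU_t$ is the propagator of (8) on $\mathcal V^k$ for $E=\nabla X^0$ and $r=0$.

By perturbation, $\mathbb PE^TE$ remains invertible on $\mathcal V^\sigma$ for all $E$ near $\nabla X^0$ in $C^1([0,1];H^\sigma)$. For such $E$, the solution of (8) in $\mathcal V^\sigma$ depends smoothly on $E$ and on the right-hand side.

*Step 3: the endpoint map.* Let $\mathcal S_R^{\sigma+2}$ consist of the fields in $\mathcal S^{\sigma+2}$ whose Fourier coefficients vanish for $|\xi|\le R$. By Lemma 7, for large $R$ the operator $\Gamma$ is injective on this space. Its range is closed and has finite codimension $N$ in $\mathcal S^\sigma$.

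By (G2), the vectors $\int_0^1A_th(t)\,dt$, with $h$ a control, are dense in $\mathcal S^\sigma$. Choose controls $h_1,\dots,h_N$ whose images form a basis of a complement of that range. For $\psi=(\varphi,c)\in\mathcal B:=\mathcal S_R^{\sigma+2}\times\mathbb R^N$ put
$$h_\psi(t)=\chi(t)\operatorname{ad}_{Z_t}\varphi+\sum_jc_jh_j(t).$$
Then
$$\psi\mapsto\int_0^1A_th_\psi(t)\,dt\quad\text{is an isomorphism }\mathcal B\to\mathcal S^\sigma. \tag{9}$$
Let $\Sigma$ be the union of the time supports of $\chi$ and the $h_j$.

For small $\psi$ define
$$\eta(t)=\int_0^tQ_sh_\psi(s)\,ds\in\mathcal M^{\sigma+1},\qquad X_t=X_t^0\circ\big(\mathrm{id}+\gamma(\eta(t))\big).$$
Let $z$ solve (8) in $\mathcal S^\sigma$ with this $X$ and $z(0)=W$. Set
$$\Phi(\psi,\mathsf D)=z(1)-\mathbb PX_1^*(W'+V)\in\mathcal S^\sigma .$$

In every composition here the outer function is smooth. So $\Phi$ is smooth in $(\psi,H)$ for fixed $r,V$. The fields $r,V$ enter affinely. Their contributions to $\Phi$ and $D_\psi\Phi$ are bounded by a constant times their $C^{\sigma+1}$ norms. Hence $\Phi$ and $D_\psi\Phi$ are jointly continuous in $(\psi,\mathsf D)$.

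If $\varphi$ is smooth, then $X_t$ is the flow of the smooth field
$$m=m^0+X^0_{t*}\big(\dot\gamma\circ(\mathrm{id}+\gamma)^{-1}\big),\qquad \gamma=\gamma(\eta(t)). \tag{10}$$
The field in parentheses is divergence-free and has integral $\int\dot\gamma=0$. It is even in setting (II). So $m$ is a control with time support in $\Sigma$. With $w=X_{t*}z$ we then have
$$\Phi(\psi,\mathsf D)=X_1^*\big(w(1)-W'-V\big). \tag{11}$$

*Step 4: solving $\Phi=0$.* Let $\mathsf D_0=(I,0,0)$, so that $\Phi(0,\mathsf D_0)=0$. Take a smooth $\psi$ and differentiate along $\theta\psi$ at $\theta=0$. By (10), the variation of $m$ is $X^0_{t*}\dot\eta=U_th_\psi$. The variation $w'$ of $w$ therefore satisfies
$$\partial_tw'+L_{m^0}w'=-L_{U_tW}U_th_\psi,\qquad w'(0)=0 .$$
Duhamel's formula and (11) give
$$D_\psi\Phi(0,\mathsf D_0)\psi=-Q_1\int_0^1A_th_\psi(t)\,dt .$$
By density this holds on all of $\mathcal B$, and by (9) this derivative is an isomorphism.

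The implicit function theorem gives an open ball $\mathcal B_0$ about $0$ and a number $\varepsilon_0>0$ with the following property. For $|\mathsf D|<\varepsilon_0$, the map $\Phi(\cdot,\mathsf D)$ has exactly one zero $\psi(\mathsf D)\in\mathcal B_0$, and $D_\psi\Phi$ is invertible there.

*Step 5: smoothness.* Let $\mathsf D_p$ be a smooth family of data with $|\mathsf D_p|<\varepsilon_0$. Let translations act on $\mathcal B$ by $\Theta_a(\varphi,c)=(\Theta_a\varphi,c)$. They preserve $\mathcal B_0$. Consider
$$\widetilde\Phi(\psi,a,p)=\Theta_a\Phi(\Theta_{-a}\psi,\mathsf D_p).$$

Both $\mathbb P$ and $\gamma$ commute with translations. So $\widetilde\Phi$ is given by the formulas of Step 3, with two changes:

* The smooth fields $X^0-\mathrm{id},Z,h_j,W,W',r,V$ are replaced by their translates. These depend smoothly on $(a,p)$ in every $C^k$ norm.
* $Q_t$ is replaced by the propagator of (8) with $E=\Theta_a\nabla X^0$ and $r=0$. By Step 2, it depends smoothly on $(a,t)$ in the operator norm of $\mathcal M^{\sigma+1}$.

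Hence $\widetilde\Phi$ is smooth in $(\psi,a,p)$. Its unique zero in $\mathcal B_0$ is $\Theta_a\psi(\mathsf D_p)$, and $D_\psi\widetilde\Phi$ is invertible there. The smooth implicit function theorem shows that $(a,p)\mapsto\Theta_a\psi(\mathsf D_p)$ is smooth. By $(\ast)$, $\varphi$ is jointly smooth in $(p,x)$.

It follows that $\eta$, $X$ and $m$ are jointly smooth. Solving (8) in every $\mathcal S^k$ shows the same for $z$, and hence for $w$ and $q$. Step 2 gives (7), and (11) gives the final condition. ∎

**Theorem 10.** *In either setting, for all $W,W'\in\mathcal S\setminus\{0\}$ there is a control that is good for $W$ and satisfies $U_1W=W'$.*

*Proof.* Apply Proposition 9 to a good loop for $W$, with $H=I$ and $r=0$. It shows that the $G$-orbit of $W$ contains a $C^{\sigma+1}$-neighborhood of $W$ in $\mathcal S$.

The orbits therefore partition $\mathcal S\setminus\{0\}$ into open sets. This set is connected, so there is only one orbit. Finally, precede a control steering $W$ to $W'$ by a good loop. ∎

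**Lemma 11.** *Let $m$ be a smooth divergence-free field on $[a,b]\times\mathbb T^d$ with time-independent mean $c$. Let $W_a,W_b\in\mathcal V\setminus\{0\}$. One can change $m$ on a compact set of times in $(a,b)$, keeping these properties, so that (2) has a smooth solution with $w(a)=W_a$ and $w(b)=W_b$.*

*Proof.* Using a cutoff in time, arrange that $m=c$ on some interval $[a',b']\subset(a,b)$. Solve (2) forward from $W_a$ up to time $a'$, and backward from $W_b$ down to time $b'$. The resulting states are nonzero.

Equation (2) is invariant under
$$(m,w)\mapsto\big(c+m(t,x-ct),\,w(t,x-ct)\big).$$
So Theorem 10 in setting (I), rescaled in time, joins these two states by a field that equals $c$ near $a'$ and $b'$. The resulting $m$ is smooth on $[a,b]$, and hence so is $w$. ∎

**Proof of Theorem 2.** Let $m$ interpolate linearly between $\frac12(u_0+v_0)$ and $\frac12(u_1+v_1)$. Apply Lemma 11 with the states $\frac12(u_0-v_0)$ and $\frac12(u_1-v_1)$. Define the force by (3). ∎

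## 5. Branching from an arbitrary smooth state

Let $V_1,\omega,\ell$ be as in Theorem 1. For $n\ge1$ put
$$\delta_n=3^{-n},\qquad \tau_n=\frac{\delta_n}{\omega(\delta_n)}+\frac1{n^2},\qquad t_n=\sum_{j\ge n}\tau_j,\qquad I_n=[t_{n+1},t_n].$$
The series converges, because $\delta_n/\omega(\delta_n)\le\frac32\int_{\delta_{n+1}}^{\delta_n}dr/\omega(r)$. Set $\kappa=3^{-\ell-3}$.

**Proposition 12.** *For all large $n_0$ there are smooth maps $\tilde m,w:(0,t_{n_0}]\to\mathcal V$ such that $m=V_1+\tilde m$ and $w$ solve (2), and $w(t)\ne0$ for every $t$. On $I_n$, for every $k\ge0$,*
$$|\nabla_{t,x}^k\tilde m|\le C_k\tau_n^{-1}\delta_n^{1-k},\qquad |\nabla^k_{t,x}(\partial_t+V_1\cdot\nabla)\tilde m|\le C_k\tau_n^{-2}\delta_n^{1-k}, \tag{12}$$
$$\|w(t)\|_{C^k}\le C_k\kappa^n\delta_n^{-k}. \tag{13}$$
*The constants do not depend on $n$.*

*Proof.* Work in setting (II), with time variable $s$ and space variable $y$. Fix any $W\in\mathcal V_-\setminus\{0\}$. The field $W(3y)$ is also odd. By Theorem 10 there is a good control steering $\kappa W(3y)$ to $W(y)$. Let $\varepsilon_0$ and $\Sigma$ be given by Proposition 9 for this control.

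*Step 1: the two-scale equation.* Let $Y_t$ be the flow of $V_1$. For $\rho=(t',\tau)$ put
$$H(\rho,s,x)=\nabla Y_{t'+\tau s}(x),\qquad s\in[0,1].$$
Fix $\rho_0\in(0,1)$ so small that $\|H(\rho,\cdot,x)-I\|_{C^1}<\varepsilon_0$ for all $x$ whenever $|t'|,|\tau|<2\rho_0$. A *profile* is a smooth function of $(\rho,s,x,y)$, with $\rho$ in this open square and $x,y\in\mathbb T^d$. Norms of profiles are taken over $\rho\in[0,\rho_0]^2$. Parity refers to $y$.

Write $D=\nabla_y+\delta\nabla_x$. For a profile $a$ that lies in $\mathcal V$ as a function of $y$, define
$$\Omega_{ij}=\Delta_y^{-1}(\partial_{y_j}a_i-\partial_{y_i}a_j),\qquad a_i^\delta=\sum_jD_j\Omega_{ij}=a_i+\delta\sum_j\partial_{x_j}\Omega_{ij}.$$
The operation $a\mapsto a^\delta$ preserves parity, and it fixes $a$ when $a$ does not depend on $x$. If $1/\delta$ is an integer, then $x\mapsto a^\delta(x,x/\delta)$ is the divergence of an antisymmetric matrix, so it lies in $\mathcal V$.

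In view of (5), define
$$\mathcal E_\delta(\mu,z,q)=H^T\Big[H\partial_sz^\delta+2(\partial_sH)z^\delta+\mu^\delta\cdot D(Hz^\delta)+z^\delta\cdot D(H\mu^\delta)\Big]+Dq .$$
This is a polynomial in $\delta$. Since $H$ does not depend on $y$, $\mathcal E_0$ is exactly the left side of (7) in the variables $(s,y)$, with parameter $(\rho,x)$.

*Step 2: solution to all orders.* Apply Proposition 9 with the data $(H,0,0)$. It gives profiles $(\mu_0,z_0,q_0)$ with
$$\mathcal E_0(\mu_0,z_0,q_0)=0,\qquad z_0|_{s=0}=\kappa W(3y),\qquad z_0|_{s=1}=W(y).$$
Let $\mathcal E_0'$ be the linearization of $\mathcal E_0$ at this triple.

Suppose that $(\mu_i,z_i,q_i)$ have been chosen for $i<j$, with $\mu_i$ even and $z_i,q_i$ odd. The coefficient of $\delta^j$ in $\mathcal E_\delta\big(\sum_{i\le j}\delta^i(\mu_i,z_i,q_i)\big)$ has the form
$$\mathcal E_0'(\mu_j,z_j,q_j)-r_j,$$
where $r_j$ is determined by the earlier profiles. Each term of $\mathcal E_\delta$ is linear in $(z,q)$ with even coefficients, so $r_j$ is odd.

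Apply Proposition 9 with the data $(H,\theta r_j,0)$, and differentiate in $\theta$ at $0$. This is legitimate locally uniformly in $(\rho,x)$, and at $\theta=0$ the assigned solution is $(\mu_0,z_0,q_0)$. We obtain profiles of the required parities with
$$\mathcal E_0'(\mu_j,z_j,q_j)=r_j,\qquad z_j|_{s=0}=z_j|_{s=1}=0,\qquad \mu_j=0\ \text{ for }s\notin\Sigma .$$

On the sum up to order $N$, the value of $\mathcal E_\delta$ is a polynomial in $\delta$, with smooth coefficients, that is divisible by $\delta^{N+1}$. Hence there is $\delta(N)>0$ such that, for $0<\delta\le\delta(N)$:

* this sum is within distance $1$ of $(\mu_0,z_0,q_0)$ in $C^N$;
* its residual has $C^N$ norm at most $\delta^N$.

For large $n$, choose $N_n\to\infty$ so slowly that $\delta_n\le\delta(N_n)$. Put
$$(\mu^{(n)},z^{(n)},q^{(n)})=\sum_{i\le N_n}\delta_n^i(\mu_i,z_i,q_i).$$
Then, for all $k$ and $N$,
$$\|(\mu^{(n)},z^{(n)})\|_{C^k}\le C_k,\qquad \|\mathcal E_{\delta_n}(\mu^{(n)},z^{(n)},q^{(n)})\|_{C^k}\le C_{k,N}\delta_n^N. \tag{14}$$

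*Step 3: the approximate solution.* Take $n_0$ large, with $t_{n_0}\le\rho_0$. For $n\ge n_0$ and $t\in I_n$, evaluate the profiles at
$$\rho=(t_{n+1},\tau_n),\qquad s=(t-t_{n+1})/\tau_n,\qquad y=3^nx .$$
Define
$$\tilde m=\frac{\delta_n}{\tau_n}Y_{t*}\big[(\mu^{(n)})^{\delta_n}\big],\qquad \tilde w=\kappa^nY_{t*}\big[(z^{(n)})^{\delta_n}\big],\qquad \tilde q\circ Y_t=\frac{\kappa^n\delta_n}{\tau_n}q^{(n)} .$$

Both vector fields take values in $\mathcal V$. The field $\tilde m$ vanishes near each $t_n$, so it is smooth on $(0,t_{n_0}]$. The field $\tilde w$ is piecewise smooth in time. It is also continuous, because the definitions on $I_n$ and $I_{n-1}$ both give
$$\tilde w(t_n)=\kappa^nY_{t_n*}[W(3^n\,\cdot)]. \tag{15}$$

Since $\tau_n^{-1}\le n^2\le\delta_n^{-1}$, each space or time derivative costs at most $C\delta_n^{-1}$. In the coordinates $Y_t$, the operator $\partial_t+V_1\cdot\nabla$ becomes $\partial_t$ and costs only $C\tau_n^{-1}$. So (14) gives (12), and also (13) with $\tilde w$ in place of $w$.

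By (5), on $I_n$ we have
$$(\partial_t\tilde w+m\cdot\nabla\tilde w+\tilde w\cdot\nabla m+\nabla\tilde q)\circ Y_t=\frac{\kappa^n}{\tau_n}H^{-T}\mathcal E_{\delta_n}(\mu^{(n)},z^{(n)},q^{(n)}).$$
Thus the residual $\mathcal R=\partial_t\tilde w+L_m\tilde w$ satisfies
$$\|\mathcal R(t)\|_k\le C_{k,N}\delta_n^N\qquad\text{for }t\in I_n\text{ and all }k,N. \tag{16}$$

*Step 4: the exact solution.* Let $U(t,t')$ be the propagator of $\partial_t+L_m$. Consider the norm
$$\|g\|_{k,n}^2=\sum_{|\alpha|\le k}\delta_n^{2|\alpha|}\|\partial^\alpha g\|_0^2 .$$
Let $g$ solve $\partial_tg+L_mg=0$. On $I_j$, with $n_0\le j\le n$, the energy estimate and (12) give
$$\frac d{dt}\|g\|_{k,n}\le C_k\sum_{i=0}^k\delta_n^i\|\nabla^{i+1}m\|_{L^\infty}\|g\|_{k,n}\le C_k\tau_j^{-1}\|g\|_{k,n}.$$
So the norm grows by at most a fixed factor on each $I_j$. Passing to the usual norm costs a factor $C\delta_n^{-k}$. Hence there are constants $M_k$ with
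$$\|U(t,t')\|_{\mathcal V^k\to\mathcal V^k}\le M_k^{\,n}\qquad\text{for }t'\in I_n,\quad t'\le t\le t_{n_0}. \tag{17}$$

Define
$$w(t)=\tilde w(t)-\int_0^tU(t,t')\mathcal R(t')\,dt' .$$
For $t\in I_n$, estimates (16) and (17) bound the $H^k$ norm of the integral by $C_{k,N}\sum_{j\ge n}M_k^j\delta_j^N$, for every $N$. So the integral converges, and it is $O(\delta_n^{N'})$ for every $N'$ in every Sobolev norm.

Thus $w$ solves $\partial_tw+L_mw=0$, is smooth for $t>0$, and satisfies (13). By (15), $\|w(t_n)\|_0\ge c\kappa^n>0$ for large $n$. The propagator between positive times is invertible, so $w(t)\ne0$ for every $t\in(0,t_{n_0}]$. ∎

## 6. Proofs of Theorem 1 and Corollary 4

**Proof of Theorem 1.** Take $m,w$ from Proposition 12, with $t_{n_0}<T$. Since $m=V_1$ near $t_{n_0}$, we can extend $m$ smoothly to $(0,T]$. We keep it divergence-free with constant mean, and arrange $m(T)=\frac12(V_2+V_3)$.

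Apply Lemma 11 on $[t_{n_0},T]$ to steer $w(t_{n_0})$ to $\frac12(V_3-V_2)$. Put $u=m+w$ and $v=m-w$, and define $f$ by (3). For $t>0$ these fields are smooth, solve (1), and satisfy $u(t)\ne v(t)$. They have the required final values. It remains to examine $t\to0$.

*Hölder bounds.* On $I_n$, estimates (12) and (13) give $\|m\|_{C^k}\le C_k\delta_n^{-k}$ and $\|w\|_{C^k}\le C_k\delta_n^{\ell+3-k}$. In particular,
$$\|w\|_{C^{\ell+2}}\le C\delta_n,\qquad \|\partial_tw\|_{C^1}=\|L_mw\|_{C^1}\le C\|m\otimes w\|_{C^3}\le C. \tag{18}$$
Also,
$$f-V_1\cdot\nabla V_1=(\partial_t+V_1\cdot\nabla)\tilde m+\tilde m\cdot\nabla V_1+\tilde m\cdot\nabla\tilde m+w\cdot\nabla w .$$
Let $g$ be any of $\tilde m$, $w$ and $f-V_1\cdot\nabla V_1$. By (12), (18) and $\tau_n^{-1}\le n^2$,
$$|g|\le Cn^4\delta_n,\qquad|\nabla_{t,x}g|\le Cn^4\qquad\text{on }I_n\times\mathbb T^d .$$
So $g$ extends continuously by $0$ at $t=0$. Its space-time $C^\beta$ seminorm on $I_n\times\mathbb T^d$ is at most $Cn^4\delta_n^{1-\beta}$. These bounds are summable in $n$ for each $\beta<1$. The triangle inequality then gives $u,v,f\in C^\beta([0,T]\times\mathbb T^d)$.

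In particular $u(0)=v(0)=V_1$. Letting the initial time tend to $0$ in the weak formulation shows that $u$ and $v$ are weak solutions with this datum.

*The tensor $F$.* By (3), $f(t)$ has mean zero. So
$$F=\Delta^{-1}\big(\nabla f+(\nabla f)^T-(\operatorname{div}f)I\big)$$
is symmetric and satisfies $\operatorname{div}F=f$. It is smooth for $t>0$. By interpolation, $f\in C([0,T];C^\beta)$ for every $\beta<1$. Schauder estimates give $F\in C([0,T];C^{1+\beta})$.

*The modulus.* Let $t\in I_n$ and $h=|x-x'|$. We use (12), the bound $\tau_n^{-1}\le\omega(\delta_n)/\delta_n$, and the concavity and monotonicity of $\omega$:
$$|\tilde m(t,x)-\tilde m(t,x')|\le C\tau_n^{-1}\min(h,\delta_n)\le C\omega(\delta_n)\min(h/\delta_n,1)\le C\omega(h).$$
The fields $V_1$ and $w$ are uniformly Lipschitz in $x$, as is $m$ for $t\ge t_{n_0}$. Moreover, $h\le C\omega(h)$ for bounded $h$. So $u$ and $v$ have modulus $\omega$. Finally, (18) gives $u-v=2w\in C([0,T];C^\ell)$. ∎

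**Proof of Corollary 4.** Put $\bar m=\frac12(\bar u+\bar v)$ and $\bar w=\frac12(\bar u-\bar v)$. In the preceding proof, take $t_{n_0}<\varepsilon/2$.

Choose finitely many disjoint closed intervals in $(t_{n_0},T]$, the last one ending at $T$, whose complement there has measure less than $\varepsilon/2$. Set $m=\bar m$ on them. If the intervals are short enough, each carries a nonzero solution of (2) with $\|w-\bar w\|_{C^k}<\varepsilon/2$. On the last one we take $w(T)=\bar w(T)$.

Extend $m$ smoothly across the gaps and apply Lemma 11 in each gap. The behavior near $t=0$ is unchanged. ∎

## 7. Proof of Proposition 3

Write $g_\epsilon=\varrho_\epsilon*g$ for a standard spatial mollification. As in [CET], we use the commutator
$$(a\otimes b)_\epsilon-a_\epsilon\otimes b_\epsilon=\frac12\iint\varrho_\epsilon(x-y)\varrho_\epsilon(x-y')\,(a(y)-a(y'))\otimes(b(y)-b(y'))\,dy\,dy' .$$
If $a$ and $b$ have modulus $\omega$, its gradient is $O(\omega(\epsilon)^2/\epsilon)$.

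(a) The fields $m=\frac12(u+v)$ and $w=\frac12(u-v)$ satisfy (2) weakly. Mollify this equation and test it with $w_\epsilon$. Since $|\nabla m_\epsilon|\le C\omega(\epsilon)/\epsilon$, we get
$$\frac d{dt}\|w_\epsilon\|_0\le C\frac{\omega(\epsilon)}\epsilon\big(\|w_\epsilon\|_0+\omega(\epsilon)\big).$$
Also $\|w-w_\epsilon\|_0\le C\omega(\epsilon)$. So there is $\Lambda\ge2$, independent of $\epsilon\le1$, such that
$$\|w(t')\|_0\le\omega(\epsilon)\ \text{ and }\ 0\le t-t'\le\frac{\epsilon}{\omega(\epsilon)}\quad\Longrightarrow\quad\|w(t)\|_0\le\Lambda\omega(\epsilon).$$

For large $j$, choose $\epsilon_j$ with $\omega(\epsilon_j)=\Lambda^{-j}$. Starting from $w(0)=0$, apply the implication successively with $j=N,N-1,\dots,i$. This gives $\|w(t)\|_0\le\Lambda^{1-i}$ for all $t\le T$ up to the time
$$\sum_{j=i}^N\frac{\epsilon_j}{\omega(\epsilon_j)}\ \ge\ \frac1\Lambda\int_{\epsilon_{N+1}}^{\epsilon_i}\frac{dr}{\omega(r)} .$$
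The right side diverges as $N\to\infty$. Letting then $i\to\infty$ gives $w=0$.

(b) For a smooth datum and force, the classical local theory gives an existence time and a $C^{1+\alpha}$ bound that depend only on their $C^{1+\alpha}$ and $C_tC_x^{1+\alpha}$ norms [BHP, Lemma 4.1]. Mollifying $f$ and passing to the limit, we obtain a solution $\bar u$ on a short time interval that is uniformly Lipschitz in $x$.

Put $g=u-\bar u$. The commutator bound gives, for a suitable pressure $\pi$,
$$\partial_tg_\epsilon+u_\epsilon\cdot\nabla g_\epsilon+g_\epsilon\cdot\nabla\bar u_\epsilon+\nabla\pi=O(\epsilon^{2\beta-1}).$$
By Grönwall's inequality, $\|g_\epsilon\|_0\le C\epsilon^{2\beta-1}\to0$. So $u=\bar u$ on that interval, and likewise $v=\bar u$. ∎
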